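\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,framed}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}{Construction}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Inv}{\mathsf{Inv}}
\newcommand{\Maj}{\mathsf{Maj}}
\newcommand{\wgt}{\mathsf{wgt}}
\newcommand{\same}{\mathsf{same}}
\newcommand{\Copy}{\mathsf{copy}}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ACp}{\mathsf{AC}^0[\oplus]}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}

\title{Non-Malleable Codes against Polynomials over $\F_2$\\
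and Circuits with Parity Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A code is non-malleable if a tampered codeword decodes either to the original
message or to an unrelated one. Explicit binary codes with unconditional
security are known against affine tampering. To our knowledge none was known
against quadratic tampering, or against constant-depth circuits with parity
gates. We construct both, using invertible extractors as wiretap encoders.

First we give, for all $k$, $d$ and $\eps$, an explicit code for $k$-bit
messages with block length $(k+d+\log(1/\eps))^{O(d)}$ that is non-malleable
with error $\eps$ against all polynomial maps of degree $d$ over $\F_2$. For
each fixed degree, the block length $n$ is thus polynomial and the error is
$2^{-n^{\Omega(1)}}$. The error can be kept negligible up to degree
$\Omega(\log n/\log\log n)$.

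Then we give a second code, of block length $k\cdot(2d)^{O(\log^2(1/\eps))}$.
For any constant error it withstands degree $n^{\Omega(1)}$, as well as $\ACp$
circuits of size $2^{n^{\Omega(1)}}$. Against $\ACp$ circuits of
quasipolynomial size it has block length $k^{1+o(1)}$ and an error that tends to
zero, although not negligibly fast.

\medskip\noindent
\textit{Keywords: Non-malleable codes, invertible extractors, wiretap channels,
polynomial tampering, small-depth circuits.}
\end{abstract}

\section{Introduction}

\begin{flushright}
\textsl{``If we want things to stay as they are, things will have to change.''}\\
\textit{--- Giuseppe Tomasi di Lampedusa}
\end{flushright}

Imagine that Alice keeps an encoded secret key on a device, and that an intruder
can apply a function of his choice to the memory of the device. He may overwrite
the memory with the encoding of another key, so Alice cannot hope to correct or
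even detect every attack. Overwriting, however, teaches him nothing. The danger
is that he turns her key into a \emph{related} one, say by flipping one of its
bits, and then watches how the device behaves. \emph{Non-malleable codes},
introduced by Dziembowski, Pietrzak and Wichs \cite{DPW}, are designed to rule
this out.

An unrestricted intruder could decode, flip a bit and encode again, so the
tampering function has to come from a restricted family. For a code over $\F_2$,
a basic way to grade these functions is by their degree. Degree one was handled
by Chattopadhyay and Li \cite{CL}. Higher degrees were handled by Ball et al.\
\cite{BCLMT}, but only over large fields. This leaves the following question,
already for degree two.
\begin{quote}
\textsl{Are there explicit binary non-malleable codes against low-degree
polynomial maps?}
\end{quote}

We answer it in the affirmative. Our starting point is the treatment of the
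wiretap channel in Cheraghchi's thesis \cite[Chapter~3]{Che} (see also
\cite{CDS}). There the decoder is a seedless extractor, and the encoder samples a
random preimage of the message. If the extractor works for the sources that remain
after conditioning on an intruder's observation, then the observation says almost
nothing about the message. The thesis does not consider non-malleability, and
secrecy alone does not imply it. We will show how to arrange a code so that
\emph{the influence of one part of the codeword on the decoding of another part
is a short, low-degree observation}. Wiretap secrecy then removes this influence.
We do this in two ways, for messages of length $k$, degree $d$ and error $\eps$.

\begin{enumerate}
\item In Section~\ref{sec:low} we obtain block length
  $n=(k+d+\log(1/\eps))^{O(d)}$ (Theorem~\ref{thm:low}). This settles the
  question for every fixed degree, with error $2^{-n^{\Omega(1)}}$.
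\item In Section~\ref{sec:high} we obtain block length
  $n=k\cdot(2d)^{O(\log^2(1/\eps))}$ (Theorem~\ref{thm:high}). The degree can now
  be polynomially large, which yields codes against $\ACp$, the class of
  constant-depth circuits with parity gates (Corollary~\ref{coro:circuits}). The
  error of this second code can be an arbitrarily small constant, or can tend to
  zero, but we are not able to make it negligible.
\end{enumerate}

Sections~\ref{sec:model} and~\ref{sec:review} describe the model and earlier
work. Section~\ref{sec:wiretap} builds the invertible extractor used by both
codes. After that, Sections~\ref{sec:low} and~\ref{sec:high} can be read in
either order. Two auxiliary proofs are left to the appendix.

\section{The Formal Model} \label{sec:model}

We identify $\zo$ with $\F_2$, write $U_n$ for a uniformly random element of
$\F_2^n$, and take logarithms to the base $2$. Two distributions are
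\emph{$\eps$-close} if they differ by at most $\eps$ on every event. A map
$\F_2^n\to\F_2^b$ has \emph{degree at most $d$} if each of its coordinates is a
polynomial of total degree at most $d$. We let $\Copy(x,m)$ be $m$ if $x$ is the
special symbol $\same$, and $x$ otherwise.

\begin{defn}[\cite{DPW}] \label{def:nm}
A \emph{code} with message length $k$ and block length $n$ consists of a
randomized encoder $\Enc\colon\zo^k\to\zo^n$ and a deterministic decoder
$\Dec\colon\zo^n\to\zo^k\cup\{\bot\}$. It is \emph{non-malleable with error
$\eps$} against a family $\mathcal F$ of maps $\zo^n\to\zo^n$ if the following
hold.
\begin{enumerate}
\item[(a)] (Decodability) For every $m$, we always have $\Dec(\Enc(m))=m$.
\item[(b)] (Non-malleability) For every $f\in\mathcal F$ there is a distribution
  $\cD_f$ on $\zo^k\cup\{\bot,\same\}$ such that, for every $m$, the distribution
  of $\Dec(f(\Enc(m)))$ is $\eps$-close to $\Copy(\cD_f,m)$.
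\end{enumerate}
The code is \emph{explicit} if, given its parameters, both maps can be computed
in time $\poly(n)$.
\end{defn}

We use two immediate consequences of the definition. First, (b) also holds for a
random $f\in\mathcal F$ that is chosen independently of the message and of the
encoder's coins, as one sees by averaging the distributions $\cD_f$. Second, a
code can be used for shorter messages with the same error, by padding the message
with zeros and truncating the output of the decoder.

A \emph{split-state} tampering function acts on a codeword
$(L,R)\in\zo^\ell\times\zo^\ell$ by $(L,R)\mapsto(F(L),G(R))$, where $F$ and $G$
are arbitrary.

\section{Review of the Related Constructions} \label{sec:review}

For a fixed $d$ there are only $2^{\poly(n)}$ maps of degree $d$. Against a family
of this size, efficient non-malleable codes can be \emph{sampled}, as shown by
Cheraghchi and Guruswami \cite{CGa} and by Faust et al.\ \cite{FMVW}, but no
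efficient way to certify the outcome is known. Ball, Dachman-Soled and Loss
\cite{BDL} (see also \cite{BSS}) give explicit codes against circuits of a fixed
polynomial size. These have inverse polynomial error and rely on an unproven
hardness assumption. Our concern is with explicit codes that need no assumptions
and no shared random string.

Much of that theory grew out of the split-state model. The first explicit code for
multi-bit messages is due to Aggarwal, Dodis and Lovett \cite{ADL}, and Cheraghchi
and Guruswami \cite{CGb} showed how to obtain such codes by inverting
non-malleable extractors. We will use the following result of Li. It is the only
non-malleable code that we take as a black box.

\begin{thm}[\cite{Li}] \label{thm:li}
For every $\ell$ there is an explicit code with block length $2\ell$ and message
length $\Omega(\ell)$ that is non-malleable against split-state tampering with
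error $2^{-\Omega(\ell)}$. \qed
\end{thm}

By padding, for all $k$ and $\lambda_0$ there is such a code with message length
$k$, error $2^{-\lambda_0}$, and $\ell=O(k+\lambda_0)$.

Following Aggarwal et al.\ \cite{ADKO}, other tampering families are often treated
by a reduction to the split-state model. This has been done for local functions
\cite{BDKM}, for $\mathsf{AC}^0$ circuits \cite{BDGMT} (improving on \cite{CL}),
and for decision trees \cite{BGW}. These reductions use the fact that each output
bit looks at few input bits, possibly after a random restriction, and they do not
apply once parity gates are present.

On the algebraic side, the code of \cite{CL} against affine maps was improved to
constant rate and exponentially small error in \cite{Li}. The recent non-malleable
extractors of Li and Zhong \cite{LZh} also concern affine tampering. The work
closest to ours is that of Ball, Chattopadhyay, Liao, Malkin and Tan \cite{BCLMT}.
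They handle bounded-degree polynomials by means of character sums, over prime
fields whose size grows polynomially with the number of variables and the degree.
We know of no earlier unconditional explicit code against degree two over $\F_2$,
or against $\ACp$, even with constant error. Table~\ref{tab} gives a summary. For
$d=1$, the parameters of \cite{Li} remain better than ours.

\begin{table}[ht]
\centering
\caption{Explicit, unconditional non-malleable codes. Circuits have constant depth.}
\label{tab}
\medskip
\begin{tabular}{|l|l|l|l|}
\hline
Tampering family & Length $n$ & Error & Source\\ \hline\hline
Affine over $\F_2$ & $O(k)$ & $2^{-\Omega(k)}$ & \cite{Li}\\
$\mathsf{AC}^0$, polynomial size & $k^{1+o(1)}$ & $n^{-\omega(1)}$ & \cite{BDGMT}\\ \hline
Degree $O(1)$ over $\F_2$ & $\poly(k)$ & $2^{-k}$ & Corollary~\ref{coro:low}\\
Degree $n^{\Omega(1)}$ over $\F_2$ & $k^{1+\gamma}$ & any constant & Theorem~\ref{thm:high}\\
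$\ACp$, size $2^{n^{\Omega(1)}}$ & $k^{1+\gamma}$ & any constant & Corollary~\ref{coro:circuits}\\
$\ACp$, quasipolynomial size & $k^{1+o(1)}$ & $2^{-(\log n)^{0.49}}$ & Corollary~\ref{coro:circuits}\\
\hline
\end{tabular}
\end{table}

\section{Invertible Extractors for Polynomial Observations} \label{sec:wiretap}

A uniform string conditioned on linear observations is an affine source, which is
why affine extractors appear in \cite{Che}. Polynomial observations call for
extractors for varieties \cite{Dvi}. We need one that is invertible and that also
\emph{has low degree itself}, however many observations it has to withstand.

The basic ingredient is the correlation bound below, in which $\Maj$ is the
majority function. The bound is not ours. We recall it from a recent preprint of
Chattopadhyay, Hatami, Lee, Lovett, Tal and Viola \cite{CHLLTV}, and it builds on
the dimension argument of Smolensky \cite{Smo}. A complete proof is given in
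Appendix~\ref{app:maj}, so nothing depends on this reference.

\begin{thm} \label{thm:maj}
Let $w$ be odd, let $X_1,\dots,X_t\in\F_2^w$ be independent and uniform, and let
$p$ be a polynomial of degree at most $D$ in $tw$ variables. Then
\[
\left|\Ex\,(-1)^{p(X_1,\dots,X_t)+\Maj(X_1)+\dots+\Maj(X_t)}\right|
\le (2D/\sqrt w)^t .
\]
\end{thm}

We first replace majority by a function whose degree is only linear in $D$.

\begin{prop} \label{prop:gadget}
Let $D\ge1$ and $w:=64D^2+1$. There is a polynomial-time computable function
$g\colon\F_2^w\to\F_2$ of degree at most $48D$ with the following properties.
\begin{enumerate}
\item Complementing all bits of $x$ changes $g(x)$.
\item For $t\ge 1$ and $X_1,\dots,X_t,p$ as in Theorem~\ref{thm:maj},
  $\left|\Ex\,(-1)^{p+g(X_1)+\dots+g(X_t)}\right|\le2^{-t}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $q$ be the power of two with $12D\le q<24D$. Put $z:=\wgt(x)-(w+1)/2$, where
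$\wgt$ is the Hamming weight, and $g(x):=1+\lfloor z/q\rfloor \bmod 2$.
Complementing $x$ replaces $z$ by $-z-1$, and
$\lfloor(-z-1)/q\rfloor=-\lfloor z/q\rfloor-1$. This gives the first property.

The value $g(x)$ depends only on $\wgt(x)\bmod 2q$. By Lucas' theorem, the binary
digits of this residue are the elementary symmetric polynomials of degrees
$1,2,4,\dots,q$. Hence $\deg g\le 2q-1\le48D$.

Finally, $g(x)=\Maj(x)$ whenever $-q\le z<q$. By Chebyshev's inequality the two
functions differ with probability at most $w/(4q^2)\le1/8$. Thus
$(-1)^{g}=(-1)^{\Maj}+e$, where $\Ex|e|\le1/4$. Substitute this in all $t$ blocks
and expand the product. In the term that takes $e$ in a set $J$ of blocks, fix the
blocks in $J$ and apply Theorem~\ref{thm:maj} to the others. Since
$2D/\sqrt w\le1/4$, the term is at most $4^{-|J|}4^{-(t-|J|)}$ in absolute value.
There are $2^t$ terms.
\end{proof}

To extract many bits we multiply by the generator matrix of a good code. This way
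of turning a correlation bound into an extractor for varieties appears in the work
of Li and Zuckerman \cite{LZu}. We state the result directly as a wiretap
guarantee.

\begin{lem} \label{lem:wiretap}
For all positive integers $k,D,b,\lambda$ there is a map
$\Ext\colon\F_2^N\to\F_2^k$ of degree at most $48D$, where
$N=O(D^2(k+b+\lambda))$, and a randomized map $\Inv\colon\F_2^k\to\F_2^N$, both
computable in time $\poly(N)$, such that for every $v\in\F_2^k$ the following hold.
\begin{enumerate}
\item[(a)] (Inversion) $\Inv(v)$ is uniformly distributed on $\Ext^{-1}(v)$.
\item[(b)] (Secrecy) For every map $P$ of degree at most $D$ with at most $b$
  output bits, $P(\Inv(v))$ is $2^{-\lambda-1}$-close to $P(U_N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta:=k+b+\lambda$. Let $G$ be a $k\times M$ generator matrix of a binary
linear code of dimension $k$ and distance at least $\Delta$, with $M=O(\Delta)$.
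A subcode of a Justesen code \cite{Jus} will do. With $g$ and $w$ from
Proposition~\ref{prop:gadget}, put $N:=Mw$ and
\[
\Ext(x_1,\dots,x_M):=G\cdot(g(x_1),\dots,g(x_M))^\top .
\]
The inverter picks a uniform solution $\beta$ of $G\beta=v$. For each $j$ it then
picks a uniform $x_j\in\F_2^w$, and complements it if $g(x_j)\ne\beta_j$. This
proves (a), and shows that every $v$ has $2^{N-k}$ preimages.

For (b), we may assume that $P$ has exactly $b$ outputs. For every
$\pi\in\F_2^b$, with $X$ uniform on $\F_2^N$,
\[
\Pr[P(\Inv(v))=\pi]=2^k\Pr[\Ext(X)=v,\ P(X)=\pi]
=2^{-b}\sum_{\xi\in\F_2^k}\sum_{\zeta\in\F_2^b}
\Ex\,(-1)^{\langle\xi,\Ext(X)+v\rangle+\langle\zeta,P(X)+\pi\rangle}.
\]
The terms with $\xi=0$ contribute $\Pr[P(X)=\pi]$. If $\xi\neq0$, then
$\langle\xi,\Ext(X)\rangle$ is the sum of $g$ over at least $\Delta$ blocks. After
fixing the other blocks, Proposition~\ref{prop:gadget} bounds the expectation by
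$2^{-\Delta}$. So the two probabilities of $\pi$ differ by at most $2^{k-\Delta}$,
and the statistical distance is at most $2^{b+k-\Delta}/2=2^{-\lambda-1}$.
\end{proof}

We call $(\Ext,\Inv)$ the \emph{wiretap code with parameters $(k,D,b,\lambda)$}.

\section{A Code with Exponentially Small Error} \label{sec:low}

Let $(L,R)$ be a split-state encoding of the message. We store $R$ as it is, and
we replace $L$ by a much longer wiretap encoding. A tampering map of degree $d$,
seen as a polynomial in the short string $R$, has few coefficients. Hence the
tampered right part depends on the left part only through a short observation,
which reveals nothing about $L$.

The other direction needs a further idea, since the left part is long enough to
absorb all of $R$. We require the left part to lie on a curve that meets every
low-dimensional subspace in few points. As $R$ varies, the tampered left part
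stays in such a subspace. It can therefore take only a few valid values, and so it
carries only a few bits about $R$.

The overall shape, in which one share is wrapped in an encoding that the intruder
has trouble producing, resembles the conditional construction of \cite{BDL}. The
use of curves that escape the images of polynomial maps goes back to the elusive
functions of Raz \cite{Raz}.

\subsection{Split-State Tampering with Leakage}

An \emph{$a$-leaky attack} on a split-state code $(\Enc_0,\Dec_0)$ is given by
functions
\[
\omega\colon\zo^\ell\to\zo^a,\qquad
F\colon\zo^\ell\times\zo^a\to\zo^\ell\cup\{\bot\},\qquad
G\colon\zo^\ell\to\zo^\ell .
\]
Its \emph{outcome} on $(L,R)$ is $\Dec_0(F(L,\omega(R)),G(R))$, where
$\Dec_0(\bot,\cdot):=\bot$. A code with a very small error automatically
withstands such attacks. Statements of this kind are known (cf.\ \cite{BFOSV}),
and we prove the version that we need in Appendix~\ref{app:leak}.

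\begin{lem} \label{lem:leak}
Let $(\Enc_0,\Dec_0)$ have message length at least $2$ and error $\eps$ against
split-state tampering. For every $a$-leaky attack there is a distribution $\cD$
such that, for every $m$, the outcome of the attack on $\Enc_0(m)$ is
$2^{a+7}\eps$-close to $\Copy(\cD,m)$.
\end{lem}

\subsection{The Construction}

We identify $\F_2^N$ with the field $\F_{2^N}$, a representation of which can be
found deterministically in time $\poly(N)$ \cite{Sho}. For a positive integer $K$,
the \emph{moment curve} is
\[
V(y):=(1,y,y^2,\dots,y^K)\in\F_2^{(K+1)N},\qquad y\in\F_{2^N}.
\]

\begin{prop} \label{prop:curve}
The map $V$ has degree at most $\lceil\log(K+1)\rceil$ over $\F_2$. Moreover, an
$\F_2$-linear subspace of dimension at most $K$ contains $V(y)$ for at most $K$
values of $y$.
\end{prop}

\begin{proof}
For $j\le K$, the power $y^j$ is a product of at most $\lceil\log(K+1)\rceil$ of
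the $\F_2$-linear maps $y\mapsto y^{2^i}$, and multiplication is $\F_2$-bilinear.
For the second claim, $K+1$ distinct points of the curve are the rows of an
invertible Vandermonde matrix. They are linearly independent over $\F_{2^N}$, and
hence over $\F_2$.
\end{proof}

\begin{framed}
\begin{constr}[Non-malleable code from the moment curve] \label{constr:low}
\leavevmode
\begin{itemize}
\item \textit{Given:} Positive integers $d,\lambda$, and a split-state code
  $(\Enc_0,\Dec_0)$ with message length $k\ge2$, parts of length $\ell$, and error
  $\eps_0$.
\item \textit{Output:} A code with message length $k$ and block length
  $n=(K+1)N+\ell$.
\item \textit{Construction:} Put
  \[
  K:=(\ell+1)^d,\qquad u:=\lceil\log(K+1)\rceil,\qquad a:=\lambda+u+2 .
  \]
  Let $(\Ext,\Inv)$ be the wiretap code with parameters
  $(\ell,\,du,\,K(a+\ell),\,\lambda+1)$, and let $N$ be its length.

  To encode $m$, sample $(L,R):=\Enc_0(m)$ and $Y:=\Inv(L)$, and output
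  $(V(Y),R)$.

  To decode $(c,r)$, let $y$ be the second field element of $c$. Output
  $\Dec_0(\Ext(y),r)$ if $c=V(y)$, and $\bot$ otherwise.
\end{itemize}
\end{constr}
\end{framed}

\subsection{The Analysis}

\begin{lem} \label{lem:low}
Construction~\ref{constr:low} is non-malleable against all maps of degree at most
$d$, with error at most $2^{-\lambda-1}+2^{a+7}\eps_0$.
\end{lem}

\begin{proof}
Decodability is clear. Let $f=(f_1,f_2)$ have degree at most $d$, where $f_1$ and
$f_2$ produce the left and the right part. Expand both in the variables of $r$:
\begin{equation} \label{eq:expand}
f_1(V(y),r)=\sum_I A_I(y)\prod_{i\in I}r_i,\qquad
f_2(V(y),r)=\sum_I B_I(y)\prod_{i\in I}r_i .
\end{equation}
Here $I$ ranges over the subsets of $\{1,\dots,\ell\}$ of size at most $d$, of
which there are at most $K$. By Proposition~\ref{prop:curve}, the vector-valued
maps $A_I$ and $B_I$ have degree at most $du$ in $y$, and the list
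\[
\Lambda(y):=\{y'\colon V(y')\text{ lies in the $\F_2$-span of the vectors }A_I(y)\}
\]
has at most $K$ elements. If $f_1(V(y),r)=V(y')$ for some $r$, then
$y'\in\Lambda(y)$.

\medskip\noindent\emph{Step 1: Replacing the tampered left part by a fingerprint.}
Let $H\colon\F_2^{(K+1)N}\to\F_2^a$ be a uniformly random linear map, independent
of everything else. It is used only in the analysis. For $\theta\in\F_2^a$, let
$\phi_H(y,\theta):=\Ext(y')$, where $y'$ is the first element of $\Lambda(y)$ with
$HV(y')=\theta$. If there is no such element, let $\phi_H(y,\theta):=\bot$.

Fix $y$ and $r$, and put $c':=f_1(V(y),r)$. Except with probability
$K2^{-a}\le2^{-\lambda-2}$ over $H$, no $y'\in\Lambda(y)$ satisfies both
$V(y')\ne c'$ and $HV(y')=Hc'$. In that case $\phi_H(y,Hc')$ equals $\Ext(y')$ if
$c'=V(y')$, and equals $\bot$ if $c'$ is not on the curve. Therefore, except with
probability $2^{-\lambda-2}$, the value $\Dec(f(\Enc(m)))$ equals
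\begin{equation} \label{eq:hybrid}
\Dec_0\Big(\phi_H\big(Y,Hf_1(V(Y),R)\big),\ f_2(V(Y),R)\Big).
\end{equation}

\medskip\noindent\emph{Step 2: Applying wiretap secrecy.}
Consider the observation
\[
P_H(y):=\big(HA_I(y),\,B_I(y)\big)_I .
\]
For each $H$ it has degree at most $du$ and at most $K(a+\ell)$ output bits. By
\eqref{eq:expand}, the values $Hf_1(V(y),r)$ and $f_2(V(y),r)$ are determined by
$\pi:=P_H(y)$ and $r$. Denote them by $\omega_\pi(r)$ and $G_\pi(r)$. With
$\Pi:=P_H(Y)$, the random variable \eqref{eq:hybrid} becomes
\begin{equation} \label{eq:ideal}
\Dec_0\big(\phi_H(Y,\omega_\Pi(R)),\ G_\Pi(R)\big).
\end{equation}

Given $H$, $L$ and $R$, the pair $(\Pi,Y)$ can be sampled in two stages. First draw
$\Pi$ from the distribution of $P_H(\Inv(L))$. Then draw $Y$ uniformly from
\[
\Omega(L,\Pi):=\{y\colon\Ext(y)=L,\ P_H(y)=\Pi\}.
\]
We modify the first stage and draw $\Pi$ from the distribution of $P_H(U_N)$,
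setting $Y:=0$ if $\Omega(L,\Pi)$ is empty. By Lemma~\ref{lem:wiretap}, this
changes the distribution of \eqref{eq:ideal} by at most $2^{-\lambda-2}$.

\medskip\noindent\emph{Step 3: Recognizing a leaky attack.}
In the modified experiment, $(H,\Pi)$ is independent of $(L,R)$, and its
distribution does not depend on $m$. We may therefore sample it before the message
is encoded. At the same time we sample, for every $l\in\zo^\ell$, a uniform element
$y_l$ of $\Omega(l,\Pi)$ (or $y_l:=0$ if this set is empty), and we later put
$Y:=y_L$. Once these choices are fixed, \eqref{eq:ideal} is the outcome of the
$a$-leaky attack given by $\omega_\Pi$, $G_\Pi$ and
$F(l,\theta):=\phi_H(y_l,\theta)$. Let $\cD_f$ be the average, over these choices,
of the distributions given by Lemma~\ref{lem:leak}. Adding the errors of the three
steps proves the lemma.
\end{proof}

It remains to choose the split-state code.

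\begin{thm} \label{thm:low}
For all positive integers $k,d,\lambda$ there is an explicit code with message
length $k$ and block length $n\le(k+d+\lambda)^{O(d)}$ that is non-malleable with
error $2^{-\lambda}$ against all maps $\F_2^n\to\F_2^n$ of degree at most $d$.
\end{thm}

\begin{proof}
We may assume $k\ge2$. Put $s:=k+d+\lambda$, and take the code of
Theorem~\ref{thm:li} with error $\eps_0\le2^{-Cs^2}$, for a constant $C\ge 1$.
Then $\ell=O(Cs^2)$ and $u=O(s\log(Cs))$. If $C$ is a large enough absolute
constant, we get $Cs^2\ge2\lambda+u+10$, that is,
$2^{a+7}\eps_0\le2^{-\lambda-1}$. Lemma~\ref{lem:low} now gives error
$2^{-\lambda}$. Moreover $K=s^{O(d)}$ and $N=O((du)^2K(a+\ell))=s^{O(d)}$, so that
$n=s^{O(d)}$. All components run in time $\poly(n)$.
\end{proof}

\begin{coro} \label{coro:low}
\leavevmode
\begin{enumerate}
\item For every constant $d$ there are explicit non-malleable codes against degree
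  $d$ with block length $\poly(k)$ and error $2^{-k}$.
\item There is an explicit infinite family of codes that are non-malleable against
  degree $\Omega(\log n/\log\log n)$ with error $n^{-\omega(1)}$.
\end{enumerate}
\end{coro}

\begin{proof}
For the first part take $\lambda=k$. For the second take $k=\lambda=d^2$, so that
$\log n=O(d\log d)$.
\end{proof}

\section{High Degrees and Circuits with Parity Gates} \label{sec:high}

The expansion \eqref{eq:expand} has too many terms when the degree is large. We now
use a different feature of Lemma~\ref{lem:wiretap}, namely that the degree and the
length of a wiretap code can be set separately. A long code of low degree and a
short code of high degree are each secure against the decoder of the other. The
idea of using two incomparable kinds of hardness is borrowed from the non-malleable
commitments of Lin, Pass and Soni \cite{LPS}, where the hardness is a computational
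assumption.

\subsection{From Polynomials to Non-Signalling Channels}

\begin{defn}
A \emph{channel on $T$ parts} is a randomized map
$(v_1,\dots,v_T)\mapsto(v'_1,\dots,v'_T)$, where $v_j,v'_j\in\zo^{\ell_j}$. It is
\emph{$\eta$-non-signalling} if, for every $j$ and every two inputs that differ only
in part $j$, the two distributions of $(v'_i)_{i\ne j}$ are $\eta$-close.
\end{defn}

Definition~\ref{def:nm} applies verbatim to families of channels.

\begin{lem} \label{lem:ns}
Let $d,\lambda,T$ and $\ell_1,\dots,\ell_T\le\ell$ be positive integers. There are
wiretap codes $(\Ext_j,\Inv_j)$ for messages of length $\ell_j$, of total length
$n\le(\ell+\lambda)(2d)^{O(T^2)}$, with the following property. For every map
$f=(f_1,\dots,f_T)\colon\F_2^n\to\F_2^n$ of degree at most $d$, the channel
\[
v'_i:=\Ext_i\big(f_i(X_1,\dots,X_T)\big),\qquad
\text{where the }X_j:=\Inv_j(v_j)\text{ are sampled independently},
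\]
is $2^{-\lambda}$-non-signalling.
\end{lem}

\begin{proof}
Put $D_j:=(48d)^j$. For $j=T,T-1,\dots,1$, let the $j$th code have parameters
$(\ell_j,D_j,b_j,\lambda)$ and length $n_j$, where $b_j:=T\ell+\sum_{i>j}n_i$. The
quantities $S_j:=(T+1)\ell+\lambda+\sum_{i\ge j}n_i$ satisfy
$S_j\le O(D_j^2)\,S_{j+1}$. This gives the bound on $n\le S_1$.

Now fix $j$, and fix $X_i$ for all $i\neq j$. For $i<j$, the string $v'_i$ is a
function of $X_j$ of degree at most $48D_i\cdot d\le D_j$. For $i>j$, the string
$v_i'$ is determined by the $n_i$ bits of $f_i$, which have degree at most
$d\le D_j$. Hence $(v'_i)_{i\ne j}$ is determined by at most $b_j$ polynomials of
degree at most $D_j$ in $X_j$. By Lemma~\ref{lem:wiretap}, changing $v_j$ changes
its distribution by at most $2^{-\lambda}$. Averaging over the fixed strings
completes the proof.
\end{proof}

\subsection{A Code for Non-Signalling Channels}

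A non-signalling channel can do much more than tamper with each part separately.
For example, it can hand the parts random bits whose sum is a bit of the message.
So we cannot appeal to Theorem~\ref{thm:li} here, and we build a code directly.

The message is additively shared among a set of parts, and this set is named by a
short \emph{tag}. If the tag is changed, the decoder misses one of the shares. If
the tag is kept, a chain of hash values protects everything that the decoder reads.
Tags are used in this way by Dolev, Dwork and Naor \cite{DDN} and, under the name
of advice, by Chattopadhyay, Goyal and Li \cite{CGL}. Chains of shrinking hash
values come from interactive authentication \cite{GN}.

\begin{framed}
\begin{constr}[Non-malleable code for non-signalling channels] \label{constr:ns}
\leavevmode
\begin{itemize}
\item \textit{Given:} Powers of two $\kappa\ge t\ge4$.
\item \textit{Output:} A code for messages $m\in\F_{2^\kappa}$, with $T=2t+2$ parts
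  of at most $4t\kappa$ bits each. There are two \emph{key parts}, and $2t$
  \emph{share parts} indexed by $(i,b)\in\{1,\dots,t\}\times\zo$.
\item \textit{Construction:} Put $r:=\log\kappa+2$. The encoder proceeds as follows.
  \begin{enumerate}
  \item Pick $z_1=(\sigma_1,\tau_1,\dots,\sigma_t,\tau_t)\in\F_{2^\kappa}^{2t}$
    uniformly.
  \item For $j=1,\dots,r-1$, let $4a_j$ be the bit length of $z_j$, and regard $z_j$
    as a polynomial of degree at most $3$ over $\F_{2^{a_j}}$. Pick
    $s_j\in\F_{2^{a_j}}$ uniformly and put $z_{j+1}:=(s_j,z_j(s_j))$. The length is
    halved at each step, so the \emph{tag} $\alpha:=z_r$ has $t$ bits.
  \item Independently, pick $v_1,\dots,v_t\in\F_{2^\kappa}$ uniformly subject to
    $v_1+\dots+v_t=m$. Put $p_i:=\tau_i+\sigma_iv_i$.
  \item Store the $z_j$ with $j$ odd in one key part, and those with $j$ even in the
    other. Store $(v_i,p_i)$ in part $(i,\alpha_i)$, and $(0,0)$ in part
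    $(i,1-\alpha_i)$.
  \end{enumerate}
  The decoder reads $z'_1,\dots,z'_r$ from the key parts. For each $j<r$ it checks
  that $z'_{j+1}$ has the form $(s,z'_j(s))$. It puts $\alpha':=z'_r$, reads
  $(v'_i,p'_i)$ from part $(i,\alpha'_i)$, and checks that
  $p'_i=\tau'_i+\sigma'_iv'_i$, where $\sigma_i',\tau_i'$ are taken from $z'_1$. It
  outputs $v'_1+\dots+v'_t$ if all checks pass, and $\bot$ otherwise.
\end{itemize}
\end{constr}
\end{framed}

\begin{lem} \label{lem:nscode}
Construction~\ref{constr:ns} is non-malleable against $\eta$-non-signalling
channels, with error at most $8\cdot2^{-t/4}+6\kappa t\eta$.
\end{lem}

\begin{proof}
Decodability is clear. Fix a channel, and call the parts $(i,\alpha_i)$
\emph{active}. Define a random variable $O$ as follows.
\begin{itemize}
\item If $\alpha'\ne\alpha$, then $O$ is the output of the decoder.
\item If both key parts and all active parts are unchanged, then $O:=\same$.
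\item In all other cases, $O:=\bot$.
\end{itemize}
We show that the decoder almost always outputs $\Copy(O,m)$, and that the
distribution of $O$ hardly depends on $m$.

\medskip\noindent\emph{Step 1: Forgeries are unlikely.}
Suppose that the decoder does not output $\Copy(O,m)$. Then $\alpha'=\alpha$, all
checks pass, and some key part or active part has changed. If a key part has
changed, take the largest $j$ with $z'_j\ne z_j$. We have $j<r$ and
$z'_{j+1}=z_{j+1}$, so that
\begin{equation} \label{eq:forgeA}
z'_j\ne z_j\quad\text{and}\quad z'_j(s_j)=z_j(s_j).
\end{equation}
If no key part has changed, then for some $i$ we have
\begin{equation} \label{eq:forgeB}
(v'_i,p'_i)\ne(v_i,p_i)\quad\text{and}\quad p'_i+p_i=\sigma_i(v'_i+v_i).
\end{equation}

Given the encoder's coins, each of these events depends on the output of a single
part. Define the \emph{local rule} of a part to be the distribution of its output,
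as a function of its own input, when all other inputs are zero. By setting the other
inputs to zero one at a time, we see that the true output of a part is always
$T\eta$-close to its local rule. So, at a cost of $T\eta$ per event, we may assume
that the part in question follows its local rule.

Consider \eqref{eq:forgeA}. The key part holding $z_j$ does not hold $z_{j+1}$. Its
input is determined by $z_1,\dots,z_j$, the seeds $s_i$ with $i>j$, and, if
$j+2\le r$, the value $z_{j+1}(s_{j+1})$. This last value has $a_j/2$ bits, and the
rest of the list is independent of $s_j$. If we substitute any fixed string for the
last value, the resulting pair $(z_j,z'_j)$ is independent of $s_j$. Then
\eqref{eq:forgeA} has probability at most $3\cdot2^{-a_j}$, as two distinct
polynomials of degree at most $3$ agree in at most three points. A union bound over
the substituted string gives $3\cdot2^{-a_j/2}$. The numbers $a_j/2$ are distinct
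integers and are at least $t/4$, so the sum over $j$ is at most $6\cdot2^{-t/4}$.

Next consider \eqref{eq:forgeB}. Given the two pairs, it holds for at most one value
of $\sigma_i$. Since $\tau_i$ is uniform, $(v_i,p_i)$ is independent of $\sigma_i$.
Thus, for each fixed $b\in\zo$, the local rule of part $(i,b)$ applied to
$(v_i,p_i)$ satisfies \eqref{eq:forgeB} with probability at most $2^{-\kappa}$. The
sum over $i$ and $b$ is at most $2t\,2^{-\kappa}\le2^{-t/4}$.

Altogether, the decoder outputs $\Copy(O,m)$ except with probability
\begin{equation} \label{eq:stepone}
7\cdot2^{-t/4}+(r-1+t)T\eta .
\end{equation}

\medskip\noindent\emph{Step 2: The distribution of $O$.}
Let $m$ and $\tilde m$ be two messages. The distribution of $(z_1,\dots,z_r)$ does not
depend on the message, so we fix these strings, and with them $\alpha$. For any $i$,
adding $m+\tilde m$ to $v_i$ and $\sigma_i(m+\tilde m)$ to $p_i$ turns a random
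encoding of $m$ into a random encoding of $\tilde m$. Only part $(i,\alpha_i)$ is
affected. Hence:
\begin{quote}
$(\ast)$ For each $i$, the joint distributions under $m$ and $\tilde m$ of the inputs
and outputs of all parts other than $(i,\alpha_i)$ are $\eta$-close.
\end{quote}

Let $E_i$ be the event that $i$ is the first position in which $\alpha'$ and $\alpha$
differ. It is determined by the key parts, and when it occurs the decoder does not
read part $(i,\alpha_i)$. So by $(\ast)$, for every set $Z$ of outcomes,
$\Pr[E_i\text{ and }O\in Z]$ changes by at most $\eta$ when $m$ is replaced by
$\tilde m$. It follows that $\Pr[\alpha'\ne\alpha\text{ and }O\in Z]$ changes by at
most $t\eta$.

Now let $\chi_0\in\zo$ indicate that both key parts are unchanged. Let $\chi_i:=1$
if part $(i,\alpha_i)$ is unchanged, and $\chi_i:=-1$ otherwise. Then
\[
\Pr[O=\same]=\Ex\Big[\chi_0\prod_{i=1}^t\frac{1+\chi_i}{2}\Big]
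=2^{-t}\sum_{J\subseteq\{1,\dots,t\}}\Ex\Big[\chi_0\prod_{i\in J}\chi_i\Big].
\]
If $J$ omits some index, the expectation changes by at most $2\eta$, by $(\ast)$. The
one remaining expectation changes by at most $2$. So $\Pr[O=\same]$ changes by at most
$2\eta+2^{1-t}$.

The third case in the definition of $O$ has probability
$1-\Pr[\alpha'\ne\alpha]-\Pr[O=\same]$. Therefore $\Pr[O\in Z]$ changes by at most
\begin{equation} \label{eq:steptwo}
2t\eta+2\eta+2^{1-t}\le T\eta+2^{-t/4}.
\end{equation}

As the distribution required by Definition~\ref{def:nm}, take that of $O$ for the
message $0$. The error is at most the sum of \eqref{eq:stepone} and
\eqref{eq:steptwo}. Since $r+t\le2\kappa$ and $T\le3t$, the lemma follows.
\end{proof}

\subsection{Instantiations}

\begin{thm} \label{thm:high}
For all positive integers $k,d$ and every $\eps\in(0,1/2]$, there is an explicit code
with message length $k$ and block length $n\le k\cdot(2d)^{O(\log^2(1/\eps))}$ that is
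non-malleable with error $\eps$ against all maps $\F_2^n\to\F_2^n$ of degree at most
$d$. In particular, for all constants $\eps,\gamma>0$ and large $k$, one can have
$n\le k^{1+\gamma}$ and $d=n^{\Omega(1)}$.
\end{thm}

\begin{proof}
Let $t$ be the least power of two that is at least $4\log(9/\eps)$, and let $\kappa$
be the least power of two that is at least $\max\{k,t\}$. Encode the message by
Construction~\ref{constr:ns}. Then encode its $T=2t+2$ parts by the wiretap codes of
Lemma~\ref{lem:ns}, with $\ell:=4t\kappa$ and $\lambda:=4\kappa$. The decoder applies
the extractors, followed by the decoder of Construction~\ref{constr:ns}.

By Lemma~\ref{lem:ns}, a map of degree at most $d$ acts on the $T$ parts as a
$2^{-4\kappa}$-non-signalling channel. By Lemma~\ref{lem:nscode}, the error is at most
\[
8\cdot2^{-t/4}+6\kappa t\,2^{-4\kappa}\le9\cdot2^{-t/4}\le\eps .
\]
The block length is at most $\kappa\cdot(2d)^{O(t^2)}$, where $\kappa\le2kt$ and
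$t=O(\log(1/\eps))$.
\end{proof}

An $\ACp$ circuit is made of NOT gates and of AND, OR and parity gates of unbounded
fan-in. Its size is the number of gates. We use the approximation theorem of Razborov.

\begin{thm}[\cite{Razb}] \label{thm:razborov}
Let $C$ be such a circuit, with any number of outputs, of size $s$ and depth $h$, and
let $\delta\in(0,1/2]$. There is a random map $f$ of degree at most
$\lceil\log(s/\delta)\rceil^h$ such that $\Pr_f[f(x)\ne C(x)]\le\delta$ for every input
$x$. \qed
\end{thm}

\begin{coro} \label{coro:circuits}
For all positive integers $k,s,h$ and every $\eps\in(0,1/2]$, there is an explicit
code with message length $k$ and block length
\[
n\le k\cdot\big(2\log(s/\eps)\big)^{O(h\log^2(1/\eps))}
\]
that is non-malleable with error $\eps$ against $\ACp$ circuits of size $s$ and depth
$h$. In particular, the following hold for every constant depth and all large $k$.
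\begin{enumerate}
\item For all constants $\eps,\gamma>0$, one can have $n\le k^{1+\gamma}$ and error
  $\eps$ against circuits of size $2^{n^{\Omega(1)}}$.
\item For every constant $c$, one can have $n=k^{1+o(1)}$ and error
  $2^{-(\log n)^{0.49}}$ against circuits of size $2^{(\log n)^c}$.
\end{enumerate}
\end{coro}

\begin{proof}
Use Theorem~\ref{thm:high} with error $\eps/2$ and degree
$d:=\lceil\log(2s/\eps)\rceil^h$. Replacing the circuit by the random map of
Theorem~\ref{thm:razborov}, with $\delta:=\eps/2$, changes the decoded value with
probability at most $\eps/2$. The random map is independent of the encoding, so
Definition~\ref{def:nm}(b) holds for it with error $\eps/2$.

For the first special case take $\log s=k^{c'}$, for a small enough constant $c'>0$.
For the second take $\log s=(2\log k)^c$ and $\log(1/\eps)=(2\log k)^{0.49}$. Then
$n/k\le2^{O((\log k)^{0.98}\log\log k)}=k^{o(1)}$, and in particular
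$\log n\le2\log k$.
\end{proof}

\section{Concluding Remarks}

We have used invertible extractors to separate the parts of a codeword from one
another in the presence of polynomial tampering. Two questions remain.

The first is whether negligible error can be achieved against $\ACp$. It would suffice
to have a code against degree $d$ with block length $\poly(k,d,\log(1/\eps))$.
Theorem~\ref{thm:low} has this form when $d$ is fixed and Theorem~\ref{thm:high} has it
when $\eps$ is fixed, but we do not know how to combine the two.

The second concerns the rate. For fixed $d$ and $\eps$, the code of
Theorem~\ref{thm:high} has constant rate, whereas the rate in
Corollary~\ref{coro:low} is at best polynomially small. Random codes against any fixed
degree have rate close to $1$ and exponentially small error \cite{CGa}. It would be
interesting to match this explicitly.

\appendix
\section{Some Technical Details}

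\subsection{Proof of Theorem~\ref{thm:maj}} \label{app:maj}

Put $\Phi:=p+\Maj(x_1)+\dots+\Maj(x_t)$. The number of points at which $\Phi=1$ is the
rank of multiplication by $\Phi$, as a linear operator on the space of all functions
$\F_2^{tw}\to\F_2$. We bound this rank from below by choosing a suitable basis.

\medskip\noindent\emph{One block.}
Let $h:=(w+1)/2$, and let $\mu$ range over the $2^{w-1}$ multilinear monomials in $w$
variables of degree at most $h-1$. We claim that the $2^w$ functions $\mu$ and
$\Maj\cdot\mu$ form a basis of the functions on $\F_2^w$. A nonzero multilinear
polynomial of degree at most $h-1$ cannot vanish on a Hamming ball of radius $h-1$:
shift the center to the origin and evaluate at the indicator vector of a monomial of
least degree. Now suppose that $A+\Maj\cdot B=0$, with $\deg A,\deg B\le h-1$. Then $A$
vanishes on the ball where $\Maj=0$, so $A=0$. Hence $B$ vanishes on the ball where
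$\Maj=1$, so $B=0$. This proves the claim.

Give $\mu$ the \emph{level} $\deg\mu$, and give $\Maj\cdot\mu$ the level
$\min\{\deg\mu+D+1,\,h\}$. Say that an operator \emph{raises levels by at most $c$} if
it maps each basis element of level $\nu$ to a combination of basis elements of level
at most $\nu+c$.

Multiplication by a variable raises levels by at most $1$. This is immediate for $\mu$
and $\Maj\cdot\mu$ when $\deg\mu\le h-2$. When $\deg\mu=h-1$, both have level at least
$h-1$, and no level exceeds $h$.

If $\deg\mu\le h-D-1$, call $\mu$ and $\Maj\cdot\mu$ a \emph{pair}, with \emph{lower}
element $\mu$ and \emph{upper} element $\Maj\cdot\mu$. Multiplication by $\Maj$ maps
each lower element to its partner, whose level is larger by exactly $D+1$. On all other
basis elements it raises the level by at most $D$. Since
$\binom wi\le2^w/\sqrt w$ for all $i$, the number $W$ of unpaired basis elements is at
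most $2^w\cdot2D/\sqrt w$.

\medskip\noindent\emph{All blocks.}
The products of one basis element from each block form a basis of the functions on
$\F_2^{tw}$. The level of a product is the sum of the levels of its factors.
Multiplication by $p$ raises levels by at most $D$. Let $\partial_j$ be the operator that
replaces the $j$th factor by its partner if that factor is a lower element, and that
gives $0$ otherwise. Then multiplication by $\Phi$ equals $\partial+E$, where
$\partial:=\partial_1+\dots+\partial_t$ increases the level by exactly $D+1$, and $E$
raises levels by at most $D$.

Let $\cB$ be the set of products that have a paired factor, and whose first paired
factor is a lower element. Then $|\cB|=(2^{tw}-W^t)/2$. For $\beta\in\cB$, let
$\hat\beta\notin\cB$ be obtained by replacing this first paired factor by its partner.
The map $\beta\mapsto\hat\beta$ is injective, and $\partial\beta$ equals $\hat\beta$ plus
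a sum of elements of $\cB$. Hence $\partial$ is injective on the span of $\cB$.

Let $\psi$ be a nonzero element of this span, and let $\psi^*$ be its component of
highest level $\nu$. The component of $\Phi\psi$ of level $\nu+D+1$ is
$\partial\psi^*\ne0$. So multiplication by $\Phi$ is injective on the span of $\cB$, and
$\Phi=1$ at $|\cB|$ or more points. The same argument applies to $\Phi+1$. Therefore
\[
\big|\Ex\,(-1)^\Phi\big|\le(W/2^w)^t\le(2D/\sqrt w)^t ,
\]
as claimed. \qed

\subsection{Proof of Lemma~\ref{lem:leak}} \label{app:leak}

We may assume that $\eps<1/2$. Write $\Pr_m$ for probabilities over $(L,R)=\Enc_0(m)$.

\medskip\noindent\emph{Product sets.}
We first show that, for all $A,B\subseteq\zo^\ell$ and all messages $m,\tilde m$,
\begin{equation} \label{eq:rect}
\big|\Pr\nolimits_m[L\in A,R\in B]-\Pr\nolimits_{\tilde m}[L\in A,R\in B]\big|\le6\eps .
\end{equation}
Choose a message $v\notin\{m,\tilde m\}$, and let $\varphi(l,r)$ be the real-valued
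indicator of $\Dec_0(l,r)=v$. For a split-state map $f$, the expectation of
$\varphi(f(L,R))$ is within $\eps$ of $\cD_f(v)$, both under $m$ and under $\tilde m$.
These two expectations thus differ by at most $2\eps$.

The function $\varphi$ is not constant. It also cannot depend on only one of its
arguments. Otherwise, some map $f$ acting on that argument alone would always flip
$\varphi$. The message $m$ would then force $\cD_f(v)\ge1-\eps$, and the message $v$
would force $\cD_f(v)\le\eps$. A sum of a nonconstant function of $l$ and a nonconstant
function of $r$ takes at least three values. Hence $\varphi$ is not a function of $l$
plus a function of $r$, and there are $l_0,l_1,r_0,r_1$ for which
\[
c:=\varphi(l_1,r_1)-\varphi(l_1,r_0)-\varphi(l_0,r_1)+\varphi(l_0,r_0)
\]
is a nonzero integer. Let $i$ and $j$ be the indicators of $L\in A$ and $R\in B$. Then
\[
c\cdot ij=\varphi(l_i,r_j)-\varphi(l_i,r_0)-\varphi(l_0,r_j)+\varphi(l_0,r_0).
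\]
The last term is constant, and each of the other three has the form $\varphi(f(L,R))$
for a split-state map $f$. This proves \eqref{eq:rect}.

\medskip\noindent\emph{Splitting the attack.}
Let $(\omega,F,G)$ be an $a$-leaky attack, with outcome $O$. For $\theta\in\zo^a$, put
$A:=\{l\colon F(l,\theta)\ne\bot\}$ and $B:=\omega^{-1}(\theta)$. Let $F_\theta$ equal
$F(\cdot,\theta)$ on $A$ and $0$ elsewhere, and let $G_\theta$ equal $G$ on $B$ and $0$
elsewhere. For every set $Z\subseteq\zo^k\cup\{\bot\}$,
\begin{align*}
\Pr\nolimits_m[R\in B,\ O\in Z]
={}&\Pr\nolimits_m[\Dec_0(F_\theta(L),G_\theta(R))\in Z]\\
&-\Pr\nolimits_m[\Dec_0(F_\theta(L),0)\in Z,\ R\notin B]\\
&-\Pr\nolimits_m[L\notin A,\ R\in B,\ \Dec_0(0,G(R))\in Z]\\
&+\Pr\nolimits_m[L\notin A,\ R\in B,\ \bot\in Z].
\end{align*}
The first term is within $\eps$ of the probability that
$\Copy(\cD_{(F_\theta,G_\theta)},m)$ lies in $Z$. Each of the other three is additive in
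$Z$, and for fixed $Z$ is the probability of a product set. By \eqref{eq:rect}, we may
evaluate these three at a fixed message in place of $m$, at a cost of $6\eps$ each.
Summing over $\theta$, we obtain a signed measure $\nu$ on $\zo^k\cup\{\bot\}$ and a
number $\rho\ge0$, both independent of $m$, such that for all $m$ and $Z$,
\begin{equation} \label{eq:signed}
\big|\Pr\nolimits_m[O\in Z]-\nu(Z)-\rho\cdot\mathbf 1[m\in Z]\big|
\le\delta:=19\cdot2^a\eps .
\end{equation}

\medskip\noindent\emph{Normalizing.}
We may assume that $\delta<1/3$, as the lemma is trivial otherwise. By
\eqref{eq:signed}, $\nu(Z)\ge-\delta$ whenever $Z$ omits some message. Every set is a
disjoint union of two such sets, so the negative part of $\nu$ has mass at most
$2\delta$. Thus \eqref{eq:signed} holds for the positive part $\nu^+$ with error
$3\delta$. Taking $Z$ to be the whole space, we see that $\rho$ plus the mass of $\nu^+$
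is within $3\delta$ of $1$. Let $\cD$ be obtained from $\nu^+$ by placing mass $\rho$ on
$\same$ and normalizing. Then $O$ is $6\delta$-close to $\Copy(\cD,m)$ for every $m$, and
$6\delta\le2^{a+7}\eps$. \qed

\begin{thebibliography}{99}
\small

\bibitem{ADKO} D.~Aggarwal, Y.~Dodis, T.~Kazana, and M.~Obremski.
Non-malleable reductions and applications. STOC 2015.

\bibitem{ADL} D.~Aggarwal, Y.~Dodis, and S.~Lovett.
Non-malleable codes from additive combinatorics. STOC 2014.

\bibitem{BCLMT} M.~Ball, E.~Chattopadhyay, J.-J.~Liao, T.~Malkin, and L.-Y.~Tan.
Non-malleability against polynomial tampering. CRYPTO 2020.

\bibitem{BDGMT} M.~Ball, D.~Dachman-Soled, S.~Guo, T.~Malkin, and L.-Y.~Tan.
Non-malleable codes for small-depth circuits. FOCS 2018.

\bibitem{BDKM} M.~Ball, D.~Dachman-Soled, M.~Kulkarni, and T.~Malkin.
Non-malleable codes for bounded depth, bounded fan-in circuits. EUROCRYPT 2016.

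\bibitem{BDL} M.~Ball, D.~Dachman-Soled, and J.~Loss.
(Nondeterministic) hardness vs.\ non-malleability. CRYPTO 2022.

\bibitem{BGW} M.~Ball, S.~Guo, and D.~Wichs.
Non-malleable codes for decision trees. CRYPTO 2019.

\bibitem{BSS} M.~Ball, R.~Shaltiel, and J.~Silbak.
Non-malleable codes with optimal rate for poly-size circuits. EUROCRYPT 2024.

\bibitem{BFOSV} G.~Brian, A.~Faonio, M.~Obremski, M.~Simkin, and D.~Venturi.
Non-malleable secret sharing against bounded joint-tampering attacks in the plain
model. CRYPTO 2020.

\bibitem{CGL} E.~Chattopadhyay, V.~Goyal, and X.~Li.
Non-malleable extractors and codes, with their many tampered extensions. STOC 2016.

\bibitem{CHLLTV} E.~Chattopadhyay, P.~Hatami, C.~H.~Lee, S.~Lovett, A.~Tal, and
E.~Viola. Exponential correlation bounds for polynomials. Preprint, 2026
(cited from memory).

\bibitem{CL} E.~Chattopadhyay and X.~Li.
Non-malleable codes and extractors for small-depth circuits, and affine functions.
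STOC 2017.

\bibitem{Che} M.~Cheraghchi.
\emph{Applications of Derandomization Theory in Coding}. Ph.D.\ thesis, EPFL, 2010.
arXiv:1107.4709.

\bibitem{CDS} M.~Cheraghchi, F.~Didier, and A.~Shokrollahi.
Invertible extractors and wiretap protocols. ISIT 2009.

\bibitem{CGa} M.~Cheraghchi and V.~Guruswami.
Capacity of non-malleable codes. ITCS 2014. arXiv:1309.0458.

\bibitem{CGb} M.~Cheraghchi and V.~Guruswami.
Non-malleable coding against bit-wise and split-state tampering. TCC 2014.
arXiv:1309.1151.

\bibitem{DDN} D.~Dolev, C.~Dwork, and M.~Naor.
Nonmalleable cryptography. \emph{SIAM Journal on Computing} 30(2), 2000.

\bibitem{Dvi} Z.~Dvir.
Extractors for varieties. \emph{Computational Complexity} 21(4), 2012.

\bibitem{DPW} S.~Dziembowski, K.~Pietrzak, and D.~Wichs.
Non-malleable codes. ICS 2010.

\bibitem{FMVW} S.~Faust, P.~Mukherjee, D.~Venturi, and D.~Wichs.
Efficient non-malleable codes and key-derivation for poly-size tampering circuits.
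EUROCRYPT 2014.

\bibitem{GN} P.~Gemmell and M.~Naor.
Codes for interactive authentication. CRYPTO 1993.

\bibitem{Jus} J.~Justesen.
A class of constructive asymptotically good algebraic codes.
\emph{IEEE Transactions on Information Theory} 18, 1972.

\bibitem{LZu} F.~Li and D.~Zuckerman.
Improved extractors for recognizable and algebraic sources. RANDOM 2019.

\bibitem{Li} X.~Li.
Two source extractors for asymptotically optimal entropy, and (many) more.
FOCS 2023. arXiv:2303.06802.

\bibitem{LZh} X.~Li and Y.~Zhong.
Non-malleable affine extractors with small error and complexity lower bounds.
arXiv:2610.02407, 2026.

\bibitem{LPS} H.~Lin, R.~Pass, and P.~Soni.
Two-round and non-interactive concurrent non-malleable commitments from time-lock
puzzles. FOCS 2017.

\bibitem{Raz} R.~Raz.
Elusive functions and lower bounds for arithmetic circuits.
\emph{Theory of Computing} 6, 2010.

\bibitem{Razb} A.~A.~Razborov.
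Lower bounds on the size of bounded depth circuits over a complete basis with logical
addition. \emph{Mathematical Notes} 41(4), 1987.

\bibitem{Sho} V.~Shoup.
New algorithms for finding irreducible polynomials over finite fields.
\emph{Mathematics of Computation} 54, 1990.

\bibitem{Smo} R.~Smolensky.
Algebraic methods in the theory of lower bounds for Boolean circuit complexity.
STOC 1987.

\end{thebibliography}
\end{document}
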